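\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title{The density of optimally pseudorandom $K_k$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for large $k$, an optimally pseudorandom $K_k$-free graph of order $n$ has degree $d=O(n^{1-1/((2-c)k)})$, where $c>0$ is an absolute constant. This disproves the conjecture that the bound $d=O(n^{1-1/(2k-3)})$ is always tight, as it is for $k=3$ by Alon and for $k=4$ by Han, Ihringer, and Van Maldeghem.

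We also construct such graphs with $d=\Theta(n^{1-1/k})$ for all $k\geq 3$. For $k\geq 6$ this improves the previous record $d=\Theta(n^{1-1/(k-1)})$ of Bishnoi, Ihringer, and Pepe.
\end{abstract}

\section{Introduction}

An \textit{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose nonprincipal adjacency eigenvalues all lie in $[-\lambda,\lambda]$. A family of such graphs is \textit{optimally pseudorandom} if $\lambda=O(\sqrt d)$; see \cite{KS} for background.

Choosing vertices greedily with the expander-mixing lemma, one finds a $K_k$ whenever $\lambda$ is small compared to $d^{k-1}/n^{k-2}$. So optimally pseudorandom $K_k$-free graphs have
\begin{equation}\label{eq:old}
 d=O\left(n^{1-\frac{1}{2k-3}}\right).
\end{equation}
Alon \cite{Alon} attained this bound for $k=3$. Han, Ihringer, and Van Maldeghem \cite{HIV} recently attained it for $k=4$, using the split Cayley hexagon. It has been conjectured that \eqref{eq:old} is tight for every $k$, see \cite{KSS,SSV} and the discussion of Question 4.7 in \cite{Morris}. We show that the theorem of \cite{HIV} does not extend to large $k$.

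\begin{Theorem}\label{thm:main}
There are absolute constants $c>0$ and $k_0$ such that, for each $k\geq k_0$, optimally pseudorandom $K_k$-free $(n,d,\lambda)$-graphs satisfy
\[
 d=O\left(n^{1-\frac{1}{(2-c)k}}\right).
\]
\end{Theorem}

This is a consequence of the following result, which holds for every $\lambda$. The greedy argument gives it with $c=0$.

\begin{Theorem}\label{thm:clique}
There are absolute constants $c,C,q_0>0$ such that every $(n,d,\lambda)$-graph with $0<d\leq n/q_0$ contains a clique of size at least
\[
 (1+c)\,\frac{\log(d/\lambda)}{\log(n/d)}-C.
\]
\end{Theorem}

In particular, for large $k$ and $p=d/n\leq 1/q_0$, the condition $\lambda\leq p^{(1-c/2)k}n$ forces a $K_k$. Mubayi and Verstra\"ete \cite{MV} showed that tightness of \eqref{eq:old} would give $r(k,t)=t^{k-1-o(1)}$, and Brada\v{c} \cite{Bradac} has since proved this estimate by other means. By Theorem \ref{thm:main}, the graphs required in \cite{MV} do not exist for large $k$.

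As for constructions, Alon and Krivelevich \cite{AK} obtained $d=\Theta(n^{1-1/(k-2)})$. Bishnoi, Ihringer, and Pepe \cite{BIP} improved this to $d=\Theta(n^{1-1/(k-1)})$, and Mattheus and Pavese \cite{MP} matched their bound in even characteristic. We gain one more step.

\begin{Theorem}\label{thm:constr}
For every $k\geq3$ there is an explicit family of optimally pseudorandom $K_k$-free $(n,d,\lambda)$-graphs with $d=\Theta(n^{1-1/k})$.
\end{Theorem}

This is the best known density for every $k\geq6$. For $k=5$ it ties with the graphs of \cite{HIV}, and for $k=4$ it is weaker.

Sections \ref{sec:constr}--\ref{sec:free} prove Theorem \ref{thm:constr}. Sections \ref{sec:upper}--\ref{sec:end} are independent of them and prove Theorems \ref{thm:main} and \ref{thm:clique}.

\paragraph*{AI Declaration}
This paper was written by an AI model. Its proofs have not been checked by a human or by a proof assistant.

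\section{The construction}\label{sec:constr}

Fix $m\geq2$, let $q$ be a large power of $2$, and put $K=\F_{q^m}$. Let $\Tr\colon K\to\F_q$ be the trace, let $\psi_0$ be the canonical additive character of $\F_q$, and put $\psi=\psi_0\circ\Tr$. Half of the elements of $K$ satisfy $\psi=-1$, so we can pick $\theta$ with $K=\F_q(\theta)$ and $\psi(\theta)=-1$. Define
\[
 U=\{u\in K:\ \Tr(u)=1,\ \psi(\theta u)=1\}.
\]
Then $0\notin U$ and $|U|=q^{m-1}/2$. The indicator function of $U$ is
\begin{equation}\label{eq:U}
 1_U(u)=\frac1{2q}\sum_{t\in\F_q}\psi_0(t)\big(\psi(tu)+\psi((t+\theta)u)\big).
\end{equation}
For $x,y\in K^2$ write $[x,y]=x_1y_2+x_2y_1$.

\begin{Definition}
The graph $\Gamma_{2m}$ has vertex set $K^2\setminus\{0\}$, with $x$ and $y$ adjacent if $[x,y]\in U$. The graph $\Gamma_{2m-1}$ is its induced subgraph on $K\times U$, the neighborhood of $(1,0)$.
\end{Definition}

\section{The spectrum}

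We use Weil's bound in the following form, see \cite[\S4]{FW}. If $\chi$ is a nontrivial multiplicative character of $K=\F_q(\theta)$, then
\begin{equation}\label{eq:weil}
 \Big|\sum_{t\in\F_q}\psi_0(t)\chi(t+\theta)\Big|\leq m\sqrt q.
\end{equation}

\begin{Proposition}\label{prop:spec}
The graphs $\Gamma_{2m}$ and $\Gamma_{2m-1}$ are $(n,d,(m+1)\sqrt d)$-graphs with $(n,d)=(q^{2m}-1,\,q^{2m-1}/2)$ and $(n,d)=(q^{2m-1}/2,\,q^{2m-2}/4)$, respectively.
\end{Proposition}

\begin{proof}
The degree of $\Gamma_{2m}$ is $q^m|U|$. Let $A$ be its adjacency matrix and $A_1$ the matrix of the relation $[x,y]=1$. The entry $A_1^2(x,y)$ is $q^m$ if $x=y$, is $1$ if $x,y$ are linearly independent, and is $0$ otherwise.

Every function on the vertices is a sum of functions $f$ with $f(\alpha x)=\chi(\alpha)f(x)$ for a character $\chi$ of $K^*$. Put $\chi(U)=\sum_{u\in U}\chi(u)$. Then $Af=\chi(U)A_1f$, and $A_1f$ transforms by $\bar\chi$. Hence $A^2f=|\chi(U)|^2A_1^2f$. If $\chi$ is trivial and $f$ has sum zero, then $A_1^2f=f$, and $|U|\leq\sqrt d$. If $\chi$ is nontrivial, then $A_1^2f=q^mf$. Gauss sums over $K$ have modulus $q^{m/2}$, so \eqref{eq:U} and \eqref{eq:weil} give
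\[
 |\chi(U)|=\frac{q^{m/2}}{2q}\Big|\sum_{t\in\F_q}\psi_0(t)\big(\bar\chi(t)+\bar\chi(t+\theta)\big)\Big|\leq\frac{m+1}{2}\,q^{(m-1)/2}.
\]
Thus $q^{m/2}|\chi(U)|\leq(m+1)\sqrt d$.

In $\Gamma_{2m-1}$ the vertices $(x,u)$ and $(x',u')$ are adjacent if $xu'+x'u\in U$, so the degree is $|U|^2$. Let $A$ now be its adjacency matrix. For $u\in U$ and $\xi\in K$, let $f_{u,\xi}(x,v)$ be $\psi(\xi x)$ if $v=u$ and $0$ otherwise. These functions form a basis, and $Af_{u,0}$ is the constant $|U|$. For $\xi\neq0$, \eqref{eq:U} gives
\[
 Af_{u,\xi}=|U|\sum_\alpha\pm f_{\xi/\alpha,\,\alpha u},
\]
summed over the nonzero $\alpha\in\F_q\cup(\F_q+\theta)$ with $\xi/\alpha\in U$. The equation $\Tr(\xi/t)=1$ has at most one solution $t\in\F_q^*$. After clearing denominators, $\Tr(\xi/(t+\theta))=1$ is a monic equation of degree $m$ in $t$. So there are at most $m+1$ terms, and the nonprincipal eigenvalues have modulus at most $(m+1)|U|$.
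\end{proof}

\section{No cliques of size \texorpdfstring{$k$}{k}}\label{sec:free}

As in \cite{MP}, the obstruction to a clique is an absolute trace. It comes from the following identity.

\begin{Lemma}\label{lem:identity}
If $v_1,\dots,v_{2m}\in K^2$ satisfy $\Tr[v_i,v_j]=1$ for all $i\neq j$, then $\sum_{i<j}[v_i,v_j]=1$.
\end{Lemma}

\begin{proof}
The form $\Tr[\cdot,\cdot]$ is alternating and nondegenerate on the $\F_q$-space $K^2$. For a basis $(w_i)$ with Gram matrix $G$, the bivector $\sum_{i<j}(G^{-1})_{ij}\,w_i\wedge w_j$ represents the dual form, so it does not depend on the basis. Hence neither does $\sum_{i<j}(G^{-1})_{ij}[w_i,w_j]$.

The Gram matrix of the $v_i$ is its own inverse, because $2m$ is even. So they form a basis, for which this sum is $\sum_{i<j}[v_i,v_j]$. Now let $(e_i)$ and $(e_i^*)$ be trace-dual bases of $K$. For the basis consisting of all $(e_i,0)$ and $(0,e_i^*)$ the sum is $\sum_ie_ie_i^*$. This equals $1$, since $\sum_i\Tr(\alpha e_ie_i^*)=\Tr(\alpha)$ for all $\alpha\in K$.
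\end{proof}

A clique $v_1,\dots,v_{2m}$ in $\Gamma_{2m}$ would give $1=\prod_{i<j}\psi(\theta[v_i,v_j])=\psi(\theta)=-1$. Therefore $\Gamma_k$ is $K_k$-free for $k=2m$, and then also for $k=2m-1$. By Proposition \ref{prop:spec}, Theorem \ref{thm:constr} follows.

\section{The upper bound}\label{sec:upper}

The orthogonality graph of a symplectic space over $\F_q$ is a useful guide. Each time we pass to the neighborhood of a vertex $x$, the ratio $\lambda/d$ grows by a factor of about $q$, which is the worst case of the greedy argument. The cause is that the points $y$ and $y+x$ become \textit{twins}: they have the same neighbors in the neighborhood of $x$. But this graph also has linearly dependent cliques, and these have unusually many common neighbors. We show that worst-case growth forces twins in any graph, and that twins force such cliques.

From now on $q\geq2$ is a real number and the graph need not be regular. Put $a(x,y)=q$ if $x,y$ are adjacent and $a(x,y)=0$ otherwise, and put $b=a-1$. Write $N(X)$ for the common neighborhood of $X$. Give each nonempty vertex set $S$ the uniform probability measure, and let $b$ act on $L^2(S)$ by $(bf)(x)=\E_{y\in S}b(x,y)f(y)$. Let $\sigma(S)>0$ be the norm of this operator and put $s(S)=\tr b^4$. For $S'\subseteq S$ with $|S'|=\nu|S|>0$ we have
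\begin{equation}\label{eq:basic}
 \sigma(S)^4\leq s(S)\leq q^2\sigma(S)^2,\qquad \sigma(S')\leq\nu^{-1}\sigma(S),\qquad s(S')\leq\nu^{-4}s(S).
\end{equation}

\begin{Proposition}\label{prop:step}
There are absolute constants $L,H,q_0$ with the following property. If $q\geq q_0$ and a graph on $V$ has $s(V)\leq q^{-H}$, then there are a clique $X$ of size $j$, where $1\leq j\leq L$, and a set $S\subseteq N(X)$ such that
\begin{enumerate}
 \item[(a)] $|S|\geq q^{-j+1/4}|V|$, or
 \item[(b)] $|S|\geq q^{-j}|V|/\log q$ and $s(S)\leq q^{2j-1}s(V)$.
\end{enumerate}
\end{Proposition}

\begin{proof}[Proof of Theorems \ref{thm:clique} and \ref{thm:main}]
Put $\delta=1/(12L)$, $c=\delta/(2L)$, and
\[
 \Phi(S)=-(1+c-2\delta)\log_q\sigma(S)-\delta\log_qs(S).
\]
Enlarge $q_0$ so that $\log_q\log q\leq\delta/2$. We claim that every graph on a set $V$ has a clique of size at least $\Phi(V)-H-1$. If $s(V)>q^{-H}$, then $\Phi(V)\leq H+1$ by \eqref{eq:basic}. Otherwise take $X$ and $S$ from Proposition \ref{prop:step}. By \eqref{eq:basic}, in the two cases $\Phi(V)-\Phi(S)$ is at most
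\[
 (1+c+2\delta)(j-\tfrac14)\quad\text{or}\quad(1+c-2\delta)(j+\tfrac\delta2)+\delta(2j-1).
\]
Both are at most $j$. Adding $X$ to a clique in $S$ proves the claim by induction on $|V|$.

For an $(n,d,\lambda)$-graph take $q=n/d$. Then $\sigma(V)\leq\lambda/d$, so $\Phi(V)\geq(1+c)\log_q(d/\lambda)-2\delta$. This is Theorem \ref{thm:clique}.

Now suppose that the graph is $K_k$-free and $\lambda=O(\sqrt d)$. If $q<q_0$, then $n$ is bounded by \eqref{eq:old}. Otherwise $d/\lambda\leq q^{\gamma}$ with $\gamma=(k+C)/(1+c)$, so $n=qd=O(q^{2\gamma+1})$. For large $k$ we have $2\gamma+1\leq(2-c)k$, and Theorem \ref{thm:main} follows.
\end{proof}

\section{Typical cliques}

The next three sections prove Proposition \ref{prop:step}. Let $c_*$ be the constant in Lemma \ref{lem:sample}. Fix a multiple $D$ of $192$ with $D\geq100/c_*$, and put
\[
 J=D^{20D},\quad R=17J,\quad \eps=\frac1{12RJ},\quad\rho=\frac1{40RJ},\quad I=\frac{5J}{\eps},\quad L=J+I.
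\]
Implied constants depend only on $D$, and $q$ is large in terms of $D$. The letter $Q$ stands for a power of $q$ whose exponent depends only on $D$; it may change from line to line. We choose $H$ last, so that $s:=s(V)$ is smaller than all the finitely many powers of $q$ to which we compare it.

Assume that neither (a) nor (b) can be achieved. We first discard some vertices. Write $b=\sum\lambda_iu_i\otimes u_i$ with orthonormal eigenfunctions $u_i$. At least half of the vertices $x$ have $\sum\lambda_i^4u_i(x)^2\leq2s$. From now on $V$ is the set of these vertices, $n=|V|$, and $\mu$ is the uniform measure on $V$. The number $s$ keeps its value, so $s(V)\leq16s$. For $\eta>0$, split the expansion of $b$ at $|\lambda_i|=2\sqrt s/\eta$ and restrict to $V$. This gives
\begin{equation}\label{eq:dec}
 b=b_0+e,\qquad\|b_0\|\leq4\sqrt s/\eta,\qquad\|e(x,\cdot)\|_2\leq\eta\ \text{ for all }x\in V,
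\end{equation}
where $\|b_0\|$ is the operator norm. By assumption, every clique $X$ of size $j\leq L$ satisfies
\begin{gather}
 \mu(N(X))\leq2q^{-j+1/4},\label{eq:H1}\\
 s(S)>q^{2j-1}s\quad\text{if }j\geq1,\ S\subseteq N(X),\ \mu(S)\geq2q^{-j}/\log q.\label{eq:H2}
\end{gather}

For a tuple $Z=(z_1,\dots,z_j)$ put $a_Z(w)=\prod_ia(z_i,w)$ and $\kappa(Z)=\prod_{i<l}a(z_i,z_l)$.

\begin{Lemma}\label{lem:mix}
Let $\mu(W)\geq1/Q$ and $j\leq L$, and let $Z$ be uniform in $W^j$. With expectations, norms and cliques taken in $W$, the following hold.
\begin{enumerate}
 \item[(i)] $\Pr_Z\big(|\E\,a_Zf-\E f|\geq\eta\big)\leq Qs\|f\|_2^4\,\eta^{-4}$ for every function $f$ and $\eta>0$.
 \item[(ii)] $\big|\E\,\kappa(Z)\prod_ig_i(z_i)-\prod_i\E g_i\big|\leq Qs^{1/4}$ whenever $|g_i|\leq Q$.
 \item[(iii)] The first $i$ vertices of a uniform ordered $j$-clique are within total variation distance $Qs^{1/4}$ of a uniform ordered $i$-clique.
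\end{enumerate}
\end{Lemma}

\begin{proof}
On $W$, \eqref{eq:dec} holds with $\|b_0\|\leq Q\sqrt s/\eta$. For (i) with $j=1$, normalize $\|f\|_2=1$ and use \eqref{eq:dec} with $\eta/2$. Then $|bf(z)|\geq\eta$ forces $|b_0f(z)|\geq\eta/2$, and Markov's inequality applies. For general $j$, add the vertices one at a time.

For (ii) and (iii), replace factors $a(z_i,z_l)$ by $1$ one at a time; in (iii) do so for the pairs not among the first $i$ vertices. Each remaining factor omits $z_i$ or $z_l$, so each replacement costs at most $Q\sigma(W)\leq Qs^{1/4}$.
\end{proof}

By (ii), at least a fraction $1/Q$ of all $j$-tuples are cliques. So passing from uniform tuples to uniform cliques multiplies probabilities by at most $Q$.

For a clique $X$ put $\phi_X(y)=\E_{w\in V}\,a_X(w)b(y,w)$. This measures the excess of neighbors of $y$ in $N(X)$. Call a clique $X$ of size $j\leq J$ \textit{typical} if
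\begin{gather}
 |q^j\mu(N(X))-1|\leq q^{-J},\label{eq:T1}\\
 \mu\{y:|\phi_X(y)|\geq\eta\}\leq q^{j+3}s\,\eta^{-4}\quad\text{for }\eta=1,q^{-1},\dots,q^{-J}.\label{eq:T2}
\end{gather}

\begin{Lemma}\label{lem:typical}
For $0\leq j\leq J$, all but a fraction $O(q^{-3/4})$ of the $j$-cliques are typical.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:mix}(i), \eqref{eq:T1} fails with probability at most $Qs$. Fix $\eta$, put $\eta_i=2^{i-J}\eta$, and apply \eqref{eq:dec} with $\eta_0/(4q)$. Let $X=(x_1,\dots,x_j)$ be a uniform ordered clique, let $X_i=(x_1,\dots,x_i)$, and let $y$ be a uniform vertex. If $|\phi_X(y)|\geq\eta$, let $i$ be least with $|\phi_{X_i}(y)|\geq\eta_i$.

Suppose first that $\E_w\,a_{X_i}(w)|e(y,w)|\leq\eta_0/2$. Then $|(b_0a_{X_i})(y)|\geq\eta_0/2$. We have $\|b_0\|^2=O(q^2s\eta^{-2})$, and $\|a_{X_i}\|_2^2\leq2q^{j+1/4}$ by \eqref{eq:H1}. So this has probability $O(q^{j+9/4}s\eta^{-4})$.

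In the other case $i\geq1$, and
\[
 \E_w\,a_{X_{i-1}}(w)|e(y,w)|>\frac{\eta_0}{2q}\geq\E_w|e(y,w)|+\frac{\eta_0}{4q},\qquad|\phi_{X_i}(y)-\phi_{X_{i-1}}(y)|\geq\eta_0.
\]
For independent uniform vertices, Lemma \ref{lem:mix}(i) bounds the probability of the first event, given $y$, by $Qs$. It bounds that of the second, given $y$ and $X_{i-1}$, by $Qs$ as well. So this case has probability at most $Qs^2$, which is negligible. Markov's inequality finishes the proof.
\end{proof}

\section{Twins}

Put $m_0=\lceil q^{J-12}sn\rceil$ and $m_1=q^{J-13}sn$. The next lemma is the only place where \eqref{eq:H2} is used. Its use of Schur products to find clustering is in the spirit of the geometric lemma in \cite{Balister}.

\begin{Lemma}\label{lem:twins}
Let $F$ be a typical $(J-1)$-clique, $W=N(F)$, and $\Delta=|W|/q$. Suppose that sets $B(y)\subseteq N(y)\cap W$, for $y\in W$, satisfy $|B(y)|\leq2\Delta$ and $\sum_y|B(y)|\geq\rho|W|\Delta$. Then for some $y\in W$ there are $m_0$ vertices $y'\in W$ with $|B(y)\cap B(y')|\geq q^{-\eps}\Delta$.
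\end{Lemma}

\begin{proof}
All expectations and operators refer to $W$, and functions act as multiplication operators. Put $j=J-1$, so that $s(W)=O(q^{4j}s)$ by \eqref{eq:basic}. Let $\alpha_z(y)=q$ if $z\in B(y)$ and $\alpha_z(y)=0$ otherwise. Put $\Lambda(y,y')=\E_z\alpha_z(y)\alpha_z(y')\leq2q$, and let $\tau$ be the fraction of pairs with $\Lambda\geq q^{1-\eps}$. It suffices to show that $\tau=\Omega(q^{2j-10}s)$, because then $\tau|W|=\Omega(q^{J-11}sn)$.

For $f\geq0$ put $s[f]=\tr(f^{1/2}bf^{1/2})^4$, which is increasing in $f$. For $Z\in W^i$ put $f_Z=\prod_l\alpha_{z_l}\leq a_Z$. We estimate
\[
 s_i=\E_{Z\in W^i}\,\kappa(Z)\,s[f_Z]
\]
at $i=I$ in two ways.

\textit{Lower bound.} By Lemma \ref{lem:mix}(ii) and convexity, $\E_Z\kappa(Z)\leq2$ and $\E_Z\kappa(Z)\E f_Z\geq\rho^I/2$. So the cliques $Z$ with $\E f_Z\geq\rho^I/8$ contribute $\Omega(1)$ to $\E_Z\kappa(Z)(\E f_Z)^4$. For such $Z$, the support $S$ of $f_Z$ lies in $N(F\cup Z)$ and has $\mu(S)=\Omega(q^{-j-I})$. As $s[f_Z]=(\E f_Z)^4s(S)$, \eqref{eq:H2} gives
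\begin{equation}\label{eq:low}
 s_I=\Omega(q^{2j+2I-1}s).
\end{equation}

\textit{Upper bound.} Fix a clique $Z\in W^i$ with $i<I$. Write $f=f_Z$ and $P=f^{1/2}bf^{1/2}$, and define the positive semidefinite kernels
\[
 M=b^2,\qquad M_Z=b\,a_Z\,b,\qquad M_f=b\,f\,b.
\]
Then $M_f\preceq M_Z\preceq q^iM$. Put $\Pi(y,y')=P^2(y,y')^2=f(y)f(y')M_f(y,y')^2$, so that $\E\Pi=s[f]$. With $a_z=a(z,\cdot)$ and $b_z=a_z-1$ we have $Pa_zP=P^2+Pb_zP$. Hence, in the Hilbert--Schmidt norm,
\begin{align*}
 s[f\alpha_z]\leq s[fa_z]&=\|a_z^{1/2}Pa_zPa_z^{1/2}\|_{\rm HS}^2
 \leq2\|a_z^{1/2}P^2a_z^{1/2}\|_{\rm HS}^2+2q^2\|Pb_zP\|_{\rm HS}^2\\
 &\leq2q\,\E_{y,y'}a_z(y)\Pi(y,y')+2q^2\,\E_{y,y'}b_z(y)b_z(y')\Pi(y,y').
\end{align*}
Multiply by $a_Z(z)$ and average over $z$. If $f(y)>0$, then $F\cup Z\cup\{y\}$ is a clique, so $\E_za_Z(z)a_z(y)\leq4q^{1/4}$ by \eqref{eq:H1}. Using also $M_Z\leq q^{-1}+qM_Z^2$ entrywise, we get
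\[
 \E_za_Z(z)s[f\alpha_z]\leq8q^{5/4}s[f]+2q^2\,\E\,M_Z\Pi\leq q^{3/2}s[f]+2q^3\,\E\,M_Z^2\Pi.
\]
Here and below, powers and products of $M,M_Z,M_f,\Pi,\Lambda$ are entrywise. The Schur product theorem gives $M_f^2M_Z^2\preceq q^iMM_Z^3$, and therefore
\[
 \E\,M_Z^2\Pi\leq4q^i\,\E_{y,y'}f(y)f(y')\big(M^4+|M|\,|M_Z-M|^3\big)(y,y').
\]
Now multiply by $\kappa(Z)$ and average over $Z$. For fixed $y,y'$, Lemma \ref{lem:mix} gives
\[
 \E_Z\kappa(Z)f_Z(y)f_Z(y')\leq\Lambda(y,y')^i+Qs^{1/4},\qquad\E_Z|M_Z-M|^3(y,y')\leq Qs^{3/4},
\]
the latter by integrating the tail bound in (i). Since $|M|\leq q^2$ and $\E M^2=s(W)$, we have $\E M^4\leq Qs$ and $\E|M|\leq Qs^{1/2}$. Thus
\[
 s_{i+1}\leq q^{3/2}s_i+8q^{i+3}\,\E\,M^4\Lambda^i+Qs^{5/4}.
\]
Moreover $\E\,M^4\Lambda^i\leq q^8(2q)^i\tau+q^{4+(1-\eps)i}s(W)$. We iterate from $s_0=s(W)$ and use $\eps I\geq4j+7$ to obtain
\[
 s_I=O\big(q^{2I+9}\tau+q^{(2-\eps)I+4j+7}s\big)+Qs^{5/4}=O\big(q^{2I+9}\tau+q^{2I}s\big).
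\]
Comparison with \eqref{eq:low} yields $\tau=\Omega(q^{2j-10}s)$.
\end{proof}

Twins let us exchange the vertices of a clique while keeping much of its common neighborhood. We write $F+y$ for $F\cup\{y\}$ and $Y-y$ for $Y\setminus\{y\}$.

\begin{Lemma}\label{lem:exchange}
There are sets $N(Y)\supseteq A_0(Y)\supseteq\dots\supseteq A_R(Y)$, for all $J$-cliques $Y$, with the following properties.
\begin{enumerate}
 \item[(i)] If $A_0(Y)\neq\emptyset$, then all subsets of $Y$ are typical.
 \item[(ii)] $\sum_Y|A_R(Y)|\geq0.9\sum_Y|N(Y)|$.
 \item[(iii)] If $h<R$, $y\in Y$, and $\emptyset\neq A\subseteq A_{h+1}(Y)$, then at least $m_1$ vertices $y'$ give a $J$-clique $Y'=Y-y+y'$ with $|A\cap A_h(Y')|\geq q^{-3\eps}|A|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $\Sigma=\sum_Y|N(Y)|$. Let $A_0(Y)=N(Y)$ if all subsets of $Y$ are typical, and $A_0(Y)=\emptyset$ otherwise. Lemmas \ref{lem:mix}(iii) and \ref{lem:typical} give $\sum|A_0(Y)|\geq0.95\,\Sigma$.

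Suppose that $A_h$ is defined. For each typical $(J-1)$-clique $F$, with $W$ and $\Delta$ as in Lemma \ref{lem:twins}, start from $B(y)=A_h(F+y)$ and repeat the following while $\sum|B(y)|\geq\rho|W|\Delta$. Take $y$ and $m_0$ vertices $y'$ as in that lemma, and add them to a list $\mathcal L(F,y)$. Call $w\in B(y)$ \textit{covered for $(F,y)$} if it lies in $B(y')$ for at least $q^{-\eps}m_0/4$ of them, and remove these $w$ from $B(y)$. As $|B(y)|\leq2\Delta$, at least $q^{-\eps}\Delta/2$ vertices are removed. So each $y$ is taken at most $4q^\eps$ times, and $|\mathcal L(F,y)|\leq4q^\eps m_0$.

Let $A_{h+1}(Y)$ consist of the $w\in A_h(Y)$ that are covered for $(Y-y,y)$ for every $y\in Y$. By Lemma \ref{lem:mix}(ii), each $W$ above contains at least $|W|\Delta/2$ ordered edges. The numbers of ordered edges in $N(F)$ sum to $J\Sigma$ over all $(J-1)$-cliques $F$. Hence this round loses at most $2\rho J\Sigma=\Sigma/(20R)$, which proves (ii).

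For (iii) put $F=Y-y$. The numbers $|A\cap A_h(F+y')|$ for $y'\in\mathcal L(F,y)$ sum to at least $q^{-\eps}m_0|A|/4$. Those below $q^{-3\eps}|A|$ contribute at most $4q^{-2\eps}m_0|A|$. So there are at least $q^{-\eps}m_0/8\geq m_1$ others.
\end{proof}

\section{Too many common neighbors}\label{sec:end}

Let $X\in V^J$ and $1\leq u\leq J$. Call $Y\in V^u$ \textit{$X$-bad} if it is a clique and
\[
 \mu(N(Y))>(1+q^{-J})q^{-u},\qquad\mu(N(X)\cap N(Y))\geq q^{-J-1/2}.
\]
In the symplectic example, dependent cliques in the span of $X$ can be $X$-bad. In our graph, \eqref{eq:H1} makes bad tuples very rare.

\begin{Lemma}\label{lem:bad}
For independent uniform $X\in V^J$ and $Y\in V^u$, the probability that $Y$ is $X$-bad is at most $Qs^{u+1}$.
\end{Lemma}

\begin{proof}
The first inequality has probability at most $Qs$ by Lemma \ref{lem:mix}(i). Fix a clique $Y$ and intersect $N(Y)$ successively with $N(x_1),\dots,N(x_J)$. Call a step \textit{slow} if the current set has measure at least $q^{-J-1/2}$ and more than a fraction $2/q$ of it survives. Given the previous steps, a step is slow with probability at most $Qs$. If $Y$ is $X$-bad, then at least $u$ steps are slow. Indeed, otherwise \eqref{eq:H1} bounds the final measure by $2q^{-u+1/4}(2/q)^{J-u+1}<q^{-J-1/2}$.
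\end{proof}

By Lemmas \ref{lem:exchange}(ii) and \ref{lem:mix}(iii), at least three quarters of the $J$-cliques $X$ satisfy $|A_R(X)|\geq|N(X)|/2>0$, and these are typical. By Lemma \ref{lem:bad}, we can fix such an $X$ for which the $X$-bad $u$-tuples have measure at most $Qs^{u+1}$ for every $u$.

Call a clique $F$ of size $t<J$ \textit{spoiled} if, for some $1\leq r\leq J-t$, the tuples $Y\in V^r$ with $(F,Y)$ $X$-bad have measure more than $s^{r+1/2}$. The spoiled ordered $t$-cliques have measure at most $Qs^{t+1/2}$. Put $\beta=q^{-3\eps R}/2$, so that $\beta^{J+1}\geq1/q$.

\begin{Lemma}\label{lem:faces}
There is a nonempty family of $J$-cliques whose subsets, called \emph{faces}, have the following properties.
\begin{enumerate}
 \item[(i)] Every face $F$ is typical, is not spoiled, and has $|N(X)\cap N(F)|\geq\beta|N(X)|$.
 \item[(ii)] For a face $F$ with $|F|<J$, the set $T_F$ of all $y\notin F$ such that $F+y$ is a face satisfies $q^{-2}m_1\leq|T_F|\leq q^{16}m_1$.
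\end{enumerate}
\end{Lemma}

\begin{proof}
For $0\leq h\leq R$ let $\mathcal F_h$ be the family of $J$-cliques $Y$ with
\[
 |A_{R-h}(Y)\cap N(X)|\geq q^{-3\eps h}|N(X)|/2.
\]
Then $X\in\mathcal F_0\subseteq\dots\subseteq\mathcal F_R$. A vertex of a member of $\mathcal F_R$ is adjacent to at least a fraction $\beta$ of $N(X)$. So it lies in $T=\{y:\phi_X(y)\geq1\}$, and $|T|\leq q^{16}m_1$ by \eqref{eq:T2}.

By Lemma \ref{lem:exchange}(iii), for $h<R$ each $(J-1)$-subset of a member of $\mathcal F_h$ lies in at least $m_1$ members of $\mathcal F_{h+1}$. Exchanging the vertices of $X$ in turn, we find
\[
 m_1^J/J!\leq|\mathcal F_J|\leq\dots\leq|\mathcal F_R|\leq q^{16J}m_1^J/J!.
\]
As $R-J=16J$, some $h$ with $J\leq h<R$ has $|\mathcal F_{h+1}|\leq q|\mathcal F_h|$. Then at most $Jq|\mathcal F_h|/m_1$ sets of size $J-1$ lie in members of $\mathcal F_h$.

Delete from $\mathcal F_h$ the members that contain a spoiled clique. Their number is at most $\sum_{t<J}Qs^{t+1/2}n^t|T|^{J-t}\leq Qs^{1/2}m_1^J\leq|\mathcal F_h|/2$. Next, as long as some $(J-1)$-set lies in at least one but fewer than $q^{-2}m_1$ members, delete these members. This removes at most $J|\mathcal F_h|/q$ more. The remaining family is as required.
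\end{proof}

We now find a face above which the cliques are dense. Put $r_i=D^{20D-i}$, and start with $F=\emptyset$ and $i=0$. Given a face $F$ of size $J-r_i$, pass to a face $F'\supseteq F$ of size $J-r_{i+1}$ with $|T_{F'}|<q^{-1/D}|T_F|$ if there is one. By Lemma \ref{lem:faces}(ii) this stops at some $i<18D$. For the final $F$ put
\[
 t=|F|,\qquad r=r_i-r_{i+1},\qquad W=N(F).
\]
Then $r$ is a multiple of $D^2$, and $0\leq J-t-r\leq2r/D$. Since $T_{F'}$ shrinks as $F'$ grows, every face $F'\supseteq F$ of size at most $t+r$ has $|T_{F'}|\geq q^{-1/D}|T_F|$. Hence
\begin{equation}\label{eq:dense}
 \Pr_{Y\in T_F^r}\big(F\cup Y\text{ is a face of size }t+r\big)\geq q^{-r/D}.
\end{equation}

The neighborhood of a random vertex of $W$ samples $T_F$ almost independently.

\begin{Lemma}\label{lem:indep}
For $h\leq r/16$ we have $\E_{Y\in T_F^h}\,|\E_{w\in W}\,a_Y(w)-1|\leq q^{-r/20}$.
\end{Lemma}

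\begin{proof}
Let $y,y',y_i$ range over $T_F$, and let $w,w'$ range over $W$. Put
\[
 M(y,y')=\E_wb(y,w)b(y',w)=\frac{\phi_{F+y}(y')-\phi_F(y')}{q^t\mu(W)}.
\]
Apply \eqref{eq:T2} to $F$ and $F+y$ with $\eta=q^{-r/6}$. Since $\mu(T_F)\geq q^{J-15}s$ and $J-t\geq r$, the fraction of $y'$ with $|M(y,y')|>4\eta$ is at most $2q^{19-r/3}$. As $|M|\leq q^2$, it follows that $\E M^2\leq q^{-r/4}$. For $2\leq l\leq h$ this gives
\[
 \E_{y_1,\dots,y_l}\Big(\E_w\prod_{i\leq l}b(y_i,w)\Big)^2=\E_{w,w'}\big(\E_yb(y,w)b(y,w')\big)^l\leq q^{2l}\,\E M^2\leq q^{-r/8}.
\]
Also $|\E_wb(y,w)|\leq3q^{-J}$ by \eqref{eq:T1}. Expanding $a=1+b$ bounds the expression in the lemma by $2^hq^{-r/16}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
For $Y\in T_F^r$ put $\pi(Y)=|N(X)\cap N(F\cup Y)|/|N(X)|$. Let $g(Y)=\pi(Y)^r$ if $Y$ is a clique of size $r$, and $g(Y)=0$ otherwise. For $w\in W$ put
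\[
 \gamma=\E_Y\,g(Y),\qquad\gamma_w=\E_Y\,g(Y)a_Y(w).
\]
We estimate $\E_w\gamma_w-\gamma$ from both sides.

\textit{Lower bound.} The function $\pi(Y)^r$ is the average, over $r$-tuples from $N(X)$, of the indicator that the tuple is completely joined to $F\cup Y$. Split $Y$ into $64$ blocks of equal length. Then $g$ is an average of products of $\{0,1\}$-valued functions of one or two blocks. Apply Lemma \ref{lem:sample} to each such product, with $\Omega=T_F^{r/64}$ and $\vartheta_w(v)=a_v(w)$. Its hypothesis holds by Lemma \ref{lem:indep}, and we obtain
\[
 \E_w(\gamma-\gamma_w)_+=O(q^{-c_*r/20})=O(q^{-5r/D}).
\]
The vertices $w\in N(X)$ form at most a fraction $2q^{-r}$ of $W$. But by \eqref{eq:dense} and Lemma \ref{lem:faces}(i) they contribute
\[
 \E_w1_{N(X)}(w)\gamma_w=q^r\,\frac{\mu(N(X))}{\mu(W)}\,\E_Yg(Y)\pi(Y)\geq\frac{q^{r+t-J}}2\,q^{-r/D}\beta^{r+1}\geq q^{-3r/D-2}.
\]
As $\gamma\leq1$, it follows that
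\begin{equation}\label{eq:final}
 \E_w\gamma_w-\gamma\geq q^{-3r/D-2}-2q^{-r}-O(q^{-5r/D})\geq q^{-4r/D}.
\end{equation}

\textit{Upper bound.} We have $\E_w\gamma_w-\gamma=\E_Yg(Y)(\ell(Y)-1)$, where
\[
 \ell(Y)=q^r\mu(N(F\cup Y))/\mu(W).
\]
If $Y$ is a clique, then $\ell(Y)\leq4q^{1/4}$ by \eqref{eq:H1}. If moreover $(F,Y)$ is not $X$-bad, then $\ell(Y)\leq1+3q^{-J}$ or $\pi(Y)\leq2q^{-1/2}$. Since $F$ is not spoiled and $\mu(T_F)\geq s$, the tuple $(F,Y)$ is $X$-bad for at most a fraction $s^{1/2}$ of all $Y\in T_F^r$. Therefore
\[
 \E_w\gamma_w-\gamma\leq3q^{-J}+4q^{1/4}\big((2q^{-1/2})^r+s^{1/2}\big)\leq q^{-r/3}.
\]
This contradicts \eqref{eq:final}, because $D\geq192$.
\end{proof}

\section{Conclusion}

Let $\nu_k$ be the supremum of all $\nu$ for which there are arbitrarily large optimally pseudorandom $K_k$-free graphs with $d=\Omega(n^{1-1/\nu})$. We know that $\nu_3=3$ and $\nu_4=5$ from \cite{Alon,HIV}, and for large $k$ we have shown that
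\[
 k\leq\nu_k\leq(2-c)k.
\]
We have not determined $\nu_k$ asymptotically, and it is natural to ask whether $\nu_k=(1+o(1))k$. Our $c$ is extremely small and our $k_0$ is extremely large. In particular, we do not know the least $k$ for which \eqref{eq:old} fails to be tight, and for $k=5$ the bounds remain $5\leq\nu_5\leq7$.

\appendix

\section{A sampling lemma}

The following lemma is proved by the weak regularity method of Frieze and Kannan \cite{FK}. It is similar to the sparse counting lemmas of Conlon, Fox, and Zhao \cite{CFZ}.

\begin{Lemma}\label{lem:sample}
There is an absolute constant $c_*>0$ with the following property. Let $\Omega$ be a finite probability space, let $v_1,\dots,v_{64}$ be independent samples from it, and let $\vartheta_w\colon\Omega\to[0,\infty)$ depend on an independent random parameter $w$. Suppose that, for some $0<\xi\leq1$,
\[
 \E_{v_1,\dots,v_h}\Big|\E_w\prod_{i\leq h}\vartheta_w(v_i)-1\Big|\leq\xi\qquad\text{for }h=1,2,4.
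\]
If $g=\prod_ig_i(v_i)\prod_{i<j}g_{ij}(v_i,v_j)$, where all factors take values in $[0,1]$, then
\[
 \E_w\Big(\E_vg-\E_v\,g\prod_i\vartheta_w(v_i)\Big)_+=O(\xi^{c_*}).
\]
\end{Lemma}

\begin{proof}
If $|f|\leq1$, then expanding the square gives $\E_w(\E_v(\vartheta_w-1)f)^2\leq3\xi$. In particular, the event $\mathcal E=\{w:\E_v\vartheta_w\leq2\}$ fails with probability at most $3\xi$, and its complement contributes at most $3\xi$. Let $\Delta_l$ be the supremum of
\[
 \E_w1_{\mathcal E}(w)\Big|\E_vg-\E_v\,g\prod_i\vartheta_w(v_i)\Big|
\]
over all such $g$ with at most $l$ factors $g_{ij}$, where the factors may now take values in $[-1,1]$. The first estimate gives $\Delta_0=O(\xi^{1/2})$.

For $l\geq1$, take the singular value decomposition $\sum\lambda_iu_i\otimes u_i'$ of one binary factor, say $g_{12}$. Then $\sum\lambda_i^2\leq1$ and $|u_i|,|u_i'|\leq1/\lambda_i$. Let $0<\eta\leq1$. At most $\eta^{-2}$ terms have $\lambda_i\geq\eta$, and together they contribute at most $\eta^{-3}\Delta_{l-1}$.

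The remainder $e$ satisfies $|e|\leq2\eta^{-3}$, $\|e\|\leq\eta$, and $\tr(ee^*)^2\leq\eta^2$. Fix $v_3,\dots,v_{64}$, so that every other factor omits $v_1$ or $v_2$. We see that $e$ contributes at most $\eta$ to $\E_vg$ in absolute value. For $w\in\mathcal E$ it contributes at most $2^{63}t_w^{1/4}$ to the weighted mean, where $t_w=\tr(\vartheta_we\,\vartheta_we^*)^2\geq0$. The hypothesis for $h=4$ gives $\E_wt_w\leq\eta^2+16\xi\eta^{-12}$. Thus
\[
 \Delta_l\leq\eta^{-3}\Delta_{l-1}+\eta+2^{63}(\eta^2+16\xi\eta^{-12})^{1/4}.
\]
If $\Delta_{l-1}=O(\xi^{\alpha})$ with $\alpha\leq1/2$, then $\eta=\xi^{\alpha/7}$ gives $\Delta_l=O(\xi^{\alpha/14})$. The lemma follows after $\binom{64}{2}$ steps.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon} N. Alon, Explicit Ramsey graphs and orthonormal labelings, \textit{Electron. J. Combin.} 1 (1994), R12.

\bibitem{AK} N. Alon and M. Krivelevich, Constructive bounds for a Ramsey-type problem, \textit{Graphs Combin.} 13 (1997), 217--225.

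\bibitem{Balister} P. Balister, B. Bollob\'as, M. Campos, S. Griffiths, E. Hurley, R. Morris, J. Sahasrabudhe, and M. Tiba, Upper bounds for multicolour Ramsey numbers, arXiv:2410.17197.

\bibitem{BIP} A. Bishnoi, F. Ihringer, and V. Pepe, A construction for clique-free pseudorandom graphs, \textit{Combinatorica} 40 (2020), 307--314.

\bibitem{Bradac} D. Brada\v{c}, Off-diagonal Ramsey numbers, arXiv:2605.28793.

\bibitem{CFZ} D. Conlon, J. Fox, and Y. Zhao, Extremal results in sparse pseudorandom graphs, \textit{Adv. Math.} 256 (2014), 206--290.

\bibitem{FK} A. Frieze and R. Kannan, Quick approximation to matrices and applications, \textit{Combinatorica} 19 (1999), 175--220.

\bibitem{FW} L. Fu and D. Wan, A class of incomplete character sums, arXiv:1303.3650.

\bibitem{HIV} J. Han, F. Ihringer, and H. Van Maldeghem, Optimally pseudorandom $K_4$-free graphs, arXiv:2609.32461.

\bibitem{KS} M. Krivelevich and B. Sudakov, Pseudo-random graphs, in \textit{More Sets, Graphs and Numbers}, Springer, 2006, 199--262.

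\bibitem{KSS} M. Krivelevich, B. Sudakov, and T. Szab\'o, Triangle factors in sparse pseudo-random graphs, \textit{Combinatorica} 24 (2004), 403--426.

\bibitem{MP} S. Mattheus and F. Pavese, A clique-free pseudorandom subgraph of the pseudo polarity graph, arXiv:2105.03755.

\bibitem{Morris} R. Morris, Some recent results in Ramsey theory, arXiv:2601.05221.

\bibitem{MV} D. Mubayi and J. Verstra\"ete, A note on pseudorandom Ramsey graphs, \textit{J. Eur. Math. Soc.} 26 (2024), 153--161.

\bibitem{SSV} B. Sudakov, T. Szab\'o, and V. H. Vu, A generalization of Tur\'an's theorem, \textit{J. Graph Theory} 49 (2005), 187--195.

\end{thebibliography}

\end{document}
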